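\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\vp}{\mathbf p}
\newcommand{\qi}{\mathbf i}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title[Kloosterman fractions and Hecke points]
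{Correlations of Kloosterman fractions and the discrepancy of Hecke points in polar caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the images of the north pole of the sphere under the integral quaternions of
odd norm $n$. For caps centred at the pole we improve the discrepancy exponent $1/3$ of
Lubotzky, Phillips and Sarnak. Equivalently, we evaluate $\sum_{m\le y}r(m)r(n-m)$ with
an error $O(n^{2/3-\delta})$. The main inputs are a power saving for correlations of
Kloosterman fractions of any order, and a resulting bound for trilinear forms in
Kloosterman sums.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and set-up}

Let $n\ge1$ be odd. We view $S^2$ as the set of pure quaternions of norm one, with north
pole $\qi$, and consider the multiset of \emph{Hecke points}
\begin{equation}\label{eq:H}
\cH(n)=\left\{\gamma\qi\gamma^{-1}:\
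\begin{matrix*}[l]\gamma=x_1+x_2\qi+x_3\mathbf j+x_4\mathbf k,\quad x_1,\dots,x_4\in\Z,\\
x_1^2+x_2^2+x_3^2+x_4^2=n\end{matrix*}\right\}\subseteq S^2 .
\end{equation}
By Jacobi's theorem it has
\[
N(n)=8\sum_{d\mid n}d=n^{1+o(1)}
\]
elements. Lubotzky, Phillips and Sarnak~\cite{LPS1,LPS2} introduced such orbits as
explicit well distributed subsets of the sphere; see also~\cite[Chapter~2]{Sar}. From
Deligne's theorem~\cite{Del} they deduced a bound for the cap discrepancy with exponent
$1/3$. The expected exponent is $1/2$.

The height of the point $\gamma\qi\gamma^{-1}$ is $2(x_1^2+x_2^2)/n-1$. The number of Hecke
points in a cap around the pole is therefore
\[
R(n,y)=\sum_{0\le m\le y}r(m)r(n-m),
\]
where $r(m)$ counts the representations of $m$ as a sum of two squares. In these terms,
the argument of~\cite{LPS1} gives
\begin{equation}\label{eq:base}
R(n,y)=N(n)\frac yn+O\left(n^{2/3+o(1)}\right),\qquad 0\le y\le n .
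\end{equation}
This is the spherical counterpart of Selberg's exponent $2/3$ in the hyperbolic circle
problem, where Chatzakos, Cherubini, Lester and Risager~\cite{CCLR} have saved a power of
the logarithm at certain Heegner points. The proof of~\eqref{eq:base} already uses the
Ramanujan bound for every Hecke eigenvalue, and we know of no earlier improvement of the
exponent.

We obtain such an improvement in Theorem~\ref{thm:main} below. The circle method reduces
the critical range to a sum of Kloosterman sums for which orthogonality just fails to
suffice, and we describe our results on this sum first.

\subsection{Trilinear forms in Kloosterman sums}

Write $e(x)=\exp(2\pi ix)$ and
\[
S(m,n;q)=\sumstar_{a\bmod q}e\left(\frac{m\bar a+na}{q}\right).
\]
For a fixed positive integer $b$, real numbers $A,B$, and coefficients with
\begin{equation}\label{eq:coeff}
|\alpha_\ell|\le(1+\ell)^{-1/2},\qquad |\beta_m|\le(1+m)^{-1/2},\qquad |\gamma_q|\le1,
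\end{equation}
we put
\[
\cK=\sum_{\substack{Q<q\le2Q\\ \gcd(q,b)=1}}\ \sum_{0\le\ell,m\le M}
\alpha_\ell\beta_m\gamma_q\,S(\bar bn,\ell+m;q)\,
e\left(\frac{A\sqrt\ell+B\sqrt m}{q}\right).
\]
The case of interest is $M\approx Q$. Here Weil's bound gives $\cK\ll Q^{5/2+o(1)}$. Opening
the Kloosterman sum and applying the Cauchy--Schwarz inequality for each $q$ gives
$\cK\ll Q^{2+o(1)}$, which corresponds exactly to the exponent in~\eqref{eq:base}. The sum
over $q$ allows us to go further.

\begin{thm}\label{thm:tri}
There are absolute constants $\eta_0,\delta_1\in(0,1)$ with the following property. If
$Q\ge2$, the coefficients satisfy~\eqref{eq:coeff}, and
\[
1\le|n|\le Q^4,\qquad M\le Q^{1+\eta_0},\qquad
Q^{3/2-\eta_0}\le|A|,|B|\le Q^{3/2+\eta_0},
\]
then $\cK\ll_b Q^{2-\delta_1}$.
\end{thm}

We derive Theorem~\ref{thm:tri} from a result on the Kloosterman fractions
\[
F_n(a,q)=\begin{cases}e(n\bar a/q),&q\ge1,\ \gcd(a,q)=1,\\ 0,&\text{otherwise},\end{cases}
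\]
regarded as functions of $u=(a,q)\in\Z^2$. It is an analogue of Chowla's conjecture for
these functions, with a power saving that is uniform in the shifts.

\begin{thm}\label{thm:corr}
For all integers $k,C\ge1$ there is $\delta(k,C)>0$ such that the following holds for
$Q\ge2$. Let $h_1,\dots,h_k\in\Z^2\cap[-Q,Q]^2$ be distinct, let
$n_1,\dots,n_k\in\Z\cap[-Q^C,Q^C]$ be not all zero, and let $\cR\subseteq[-Q,Q]^2$ be a
rectangle with sides parallel to the axes. Then
\[
\sum_{u=(a,q)\in\cR\cap\Z^2}\lambda(a)\mu(q)\prod_{i=1}^kF_{n_i}(u+h_i)
\ll_{k,C}Q^{2-\delta(k,C)}
\]
for all functions $\lambda,\mu$ bounded by $1$.
\end{thm}

For $k=1$ these are the bilinear forms of Duke, Friedlander and Iwaniec~\cite{DFI2}. Their
estimate was improved by Bettin and Chandee~\cite{BC}, by Dong, Robles and
Zeindler~\cite{DRZ}, and by Pascadi~\cite{Pas}, who saves $Q^{1/12-o(1)}$ for
$|n_1|\ll Q^{4/3}$. Our exponent is much weaker, but we need $k=4$. In that case the sum
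over $a$ has length $Q$ and modulus about $Q^4$, so it cannot be treated by completion.

Instead of summing along horizontal lines, we sum along lines in many rational directions.
Almost every $u$ lies on the expected number of lines for which all $k$ moduli have a small
prime factor. On these lines the $q$-analogue of van der Corput's method, due to
Heath-Brown~\cite{HB1}, applies. The idea of selecting a factorable modulus from many
candidates also appears in his work on cubic Weyl sums~\cite{HB3}.

\subsection{Discrepancy}

For a family $\cA$ of measurable subsets of $S^2$ we write
\[
D(n,\cA)=\sup_{X\in\cA}\left|\frac{\#(\cH(n)\cap X)}{N(n)}
-\frac{\operatorname{area}(X)}{4\pi}\right|.
\]
Let $\cC$ be the family of all caps and $\cP$ the family of caps centred at $\qi$. The bound
of Lubotzky, Phillips and Sarnak reads
\[
D(n,\cP)\le D(n,\cC)\le n^{-1/3+o(1)} .
\]
It is stated in~\cite{LPS1} for prime power norms, and the proof is the same for all odd $n$.
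Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $\delta>0$ such that, for all odd $n$ and all $0\le y\le n$,
\[
R(n,y)=N(n)\frac yn+O\left(n^{2/3-\delta}\right).
\]
In particular, $D(n,\cP)\ll n^{-1/3-\delta}$.
\end{thm}

Since $N(n)\ge8n$, we obtain an asymptotic formula in intervals shorter than $n^{2/3}$, that
is, in horizontal bands of area less than $n^{-1/3}$.

\begin{cor}
If $n$ is odd, $H\ge n^{2/3-\delta/2}$ and $0\le y\le n-H$, then
\[
\sum_{y<m\le y+H}r(m)r(n-m)=N(n)\frac Hn\left(1+O(n^{-\delta/2})\right).
\]
\end{cor}

\begin{rem}
The constant $\delta$ is effective but very small, and we have not tried to optimise it. We
do not improve the bound for $D(n,\cC)$. Our argument uses that the generating function of a
thin horizontal band is a product of two binary theta sums, and this fails for a general
centre.
\end{rem}

\section{Preliminaries}

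\subsection{Notation and conventions}

A bar denotes the inverse modulo the relevant denominator, or complex conjugation. A star
restricts a sum to reduced residue classes, and $\tau$ is the divisor function. Sums over
subsets of $\R^2$ run over their integer points.

Throughout, $\eta>0$ is a small fixed number. Implied constants may depend on $k$, $C$, $b$,
$\eta$ and on fixed smooth functions. We write
\[
U\preccurlyeq V\quad\Longleftrightarrow\quad U\ll VX^{O(\eta)},
\]
where $X=Q$ in Section~\ref{sec:tri}, $X=n$ in Section~\ref{sec:disc}, and the constant in
$O(\eta)$ is absolute. A quantity is \emph{negligible} if it is $O_j(X^{-j})$ for every $j$.

\subsection{Differencing}

We put $\Delta_tf(x)=f(x+t)\overline{f(x)}$.

\begin{lem}\label{lem:vdC}
Let $\nu\in\{1,2\}$, and let $f,g$ be functions on $\Z^\nu$ bounded by $1$. Suppose that $f$
is supported in a cube of side $N$ and that $g(x+s)=g(x)$ for some non-zero $s\in\Z^\nu$. If
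$H\ge2$ is an integer with $H|s|\le N$, then
\[
\Bigl|\frac1{N^\nu}\sum_xg(x)f(x)\Bigr|^2
\ll\frac1H+\max_{1\le j<H}\Bigl|\frac1{N^\nu}\sum_x\Delta_{js}f(x)\Bigr|.
\]
\end{lem}

\begin{proof}
The sum on the left equals $H^{-1}\sum_xg(x)\sum_{j=1}^Hf(x+js)$, and only $O(N^\nu)$ values
of $x$ contribute. Apply the Cauchy--Schwarz inequality in $x$ and expand the square.
\end{proof}

\subsection{Hecke operators on the sphere}

For odd $n$ let $T_n\phi(x)=\frac18\sum_\gamma\phi(\gamma x\gamma^{-1})$, with $\gamma$ as
in~\eqref{eq:H}. These operators are self-adjoint and satisfy the Hecke relations. Their
eigenvalues on spherical harmonics of degree $k\ge1$ come from holomorphic cusp forms of weight
$2k+2$. By Deligne's theorem they are at most $\tau(n)\sqrt n$ in absolute value;
see~\cite{LPS1,LPS2} and~\cite[Chapter~2]{Sar}.

Let $P_k$ be the Legendre polynomial. For a real eigenbasis $\phi_1,\dots,\phi_{2k+1}$ of degree
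$k$, orthonormal for the probability measure, we have
$(2k+1)P_k(\langle x,x'\rangle)=\sum_j\phi_j(x)\phi_j(x')$. Since $P_k(1)=1$, it follows that
\begin{equation}\label{eq:Deligne}
\Bigl|\sum_{0\le m\le n}r(m)r(n-m)P_k\Bigl(\frac{2m}n-1\Bigr)\Bigr|\le8\tau(n)\sqrt n,
\qquad k\ge1 .
\end{equation}

\subsection{The delta symbol and Poisson summation}

We use the delta symbol of Duke, Friedlander and Iwaniec~\cite{DFI1} and
Heath-Brown~\cite{HB2}, in the form given by Marmon and Vishe~\cite[Proposition~1.2]{MV}.

\begin{lem}\label{lem:delta}
Let $Q\ge1$. There are smooth functions $p_q(z)\ll1$ such that, for all $m\in\Z$ and $j\ge0$,
\[
\mathbf 1_{m=0}=\sum_{q\le Q}\ \sumstar_{a\bmod q}\int_{|z|<(qQ)^{-1+\eta}}
p_q(z)\,e\bigl((a/q+z)m\bigr)\,dz+O_j(Q^{-j}),
\]
and $p_q(z)=1+O_j((q/Q)^j)$ for $|z|\le Q^{-2}$.
\end{lem}

If $f$ is smooth with compact support in $(0,\infty)$, then Poisson summation on $\Z^2$ gives
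\begin{equation}\label{eq:Poisson}
\sum_mr(m)f(m)e\Bigl(\frac{am}q\Bigr)=\frac\pi{q^2}\sum_{\xi\in\Z^2}G(a,\xi;q)
\int_0^\infty f(t)J_0\Bigl(\frac{2\pi|\xi|\sqrt t}q\Bigr)dt,
\end{equation}
where $G(a,\xi;q)=\sum_{x\in(\Z/q\Z)^2}e((a|x|^2+\xi\cdot x)/q)$. For $x\ge1$ we have
\begin{equation}\label{eq:Bessel}
\begin{gathered}
J_0(2\pi x)=x^{-1/2}\bigl(W(x)e(x)+\overline{W(x)}e(-x)\bigr),\\
W^{(j)}(x)\ll_jx^{-j},\qquad W(x)=\frac{e(-1/8)}{2\pi}+O(x^{-1}).
\end{gathered}
\end{equation}

For $\gcd(a,q)=1$ the Gauss sums are evaluated by completing the square. They vanish unless
$\xi$ has the parity shown in the table below. In the table $\chi$ is the non-trivial character
modulo $4$, and the integer $m$ is defined by $|\xi|^2=gm$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c|c}
q&\xi_1,\xi_2&g&q_0&G(a,\xi;q)&b&\epsilon\\ \hline
\text{odd}&\text{arbitrary}&1&q&\chi(q)q\,e(-\overline{4a}m/q_0)&4&1\\
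2\bmod4&\text{both odd}&2&q/2&2\chi(q_0)q\,e(-\overline{4a}m/q_0)&8&-4\\
0\bmod4&\text{both even}&4&q&2i\chi(a)q\,e(-\bar am/q_0)&1&-4
\end{array}
\]
Hence, for odd $n$ and for $\xi,\xi'$ of the right parity with $|\xi|^2=g\ell$ and $|\xi'|^2=gm$,
\begin{equation}\label{eq:Gauss}
\sumstar_{a\bmod q}e\Bigl(-\frac{an}q\Bigr)G(a,\xi;q)G(a,\xi';q)
=\epsilon q^2S(\bar bn,\ell+m;q_0).
\end{equation}
In the second row we have used that $e(-an/q)=-e(-\bar2an/q_0)$.

\section{Bounding the correlations of Kloosterman fractions}

\subsection{Preliminary reduction}

We may assume that $Q$ is large in terms of $k$ and $C$. We first remove $\mu$ and $\lambda$ by two
applications of Lemma~\ref{lem:vdC}, with $s=(1,0)$ and $s=(0,1)$ and with $H=\lfloor Q\rfloor$.
Since $F_nF_{n'}=F_{n+n'}$ and $\overline{F_n}=F_{-n}$, the result is an unweighted sum of the same
kind, over a rectangle, with at most $4k$ distinct shifts. Its numerators are the coefficients of
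the Laurent polynomial
\[
(X_1^{j}-1)(X_2^{j'}-1)\sum_{i=1}^kn_iX_1^{h_{i,1}}X_2^{h_{i,2}}
\]
for some $1\le j,j'<Q$, so they are not all zero. After adjusting $k$, $C$ and $Q$, it is therefore
enough to bound
\[
\cS=\sum_{u\in\cR}\Psi(u),\qquad\Psi(u)=\prod_{i=1}^kF_{n_i}(u+h_i),\qquad n_1\ne0 .
\]

We set
\[
K=Q^{1/(20k)},\qquad P=K^4 .
\]
The summand vanishes if $q+h_{i,2}\le0$ for some $i$. At the cost of an error $O(Q^2/K)$ we may thus
shrink $\cR$ so that
\begin{equation}\label{eq:qlarge}
q+h_{i,2}\ge Q/K\qquad\text{for all }(a,q)\in\cR\text{ and all }i.
\end{equation}

\subsection{Choosing the directions}

Let $\cV$ be the set of primitive vectors $v\in(K,2K]^2$ with $\det(v,h_i-h_1)\ne0$ for
$2\le i\le k$. Then $\#\cV\asymp K^2$. Let $\vp=(p_1,\dots,p_k)$ run over the tuples of distinct
primes in $(P,2P]$, and write $[\vp]=p_1\cdots p_k$. We define
\[
\Lambda(v,\vp)=\{u\in\Z^2:\ p_i\mid\det(v,u+h_i)\text{ for }1\le i\le k\}.
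\]
This set has density $1/[\vp]$. We also put
\[
W_v(u)=\#\{\vp:\ u\in\Lambda(v,\vp)\},\qquad
\omega=\sum_\vp\frac1{[\vp]}\gg(\log Q)^{-k}.
\]
The next lemma is a variance estimate in the manner of Tur\'an.

\begin{lem}\label{lem:var}
We have
\[
\sum_{u\in[-Q,Q]^2}\Bigl(\sum_{v\in\cV}\bigl(W_v(u)-\omega\bigr)\Bigr)^2\ll Q^2K^2 .
\]
\end{lem}

\begin{proof}
Expanding the square, we obtain $O(K^4P^{2k})$ functions
\[
\Bigl(\mathbf 1_{\Lambda(v,\vp)}-\frac1{[\vp]}\Bigr)
\Bigl(\mathbf 1_{\Lambda(v',\vp')}-\frac1{[\vp']}\Bigr),
\]
each with a period $O(P^{2k})$ in both coordinates. Replacing each of them by its mean value costs
$O(K^4P^{4k}Q)=O(K^4Q^{9/5})=O(Q^2K^2)$ in total.

If $v\ne v'$, then $0<|\det(v,v')|<P$. So $u\mapsto(\det(v,u),\det(v',u))$ is a bijection modulo
every prime exceeding $P$, and the mean value is zero. If $v=v'$, the mean values add up to at most
\[
\sum_{\vp,\vp'}\frac1{\operatorname{lcm}([\vp],[\vp'])}\ll1,
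\]
because $\sum_{P<p\le2P}1/p\ll1$. Summing over $v$ gives the claim.
\end{proof}

By Lemma~\ref{lem:var} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:split}
\cS=\frac1{\omega\,\#\cV}\sum_{v\in\cV}\sum_\vp\ \sum_{u\in\cR\cap\Lambda(v,\vp)}\Psi(u)
+O\Bigl(\frac{Q^2}{\omega K}\Bigr).
\end{equation}

\subsection{Sums along a line}

Fix $v\in\cV$ and choose $v'\in\Z^2$ with $\det(v,v')=1$. We write $u=dv+cv'$, so that
$c=\det(v,u)$. If $u=(a,q)$ is primitive, $q\ge1$ and $c\ne0$, then
\begin{equation}\label{eq:recip}
\frac{\bar a}q\equiv\frac{\bar d}c-\frac{v_2}{cq}\pmod1 .
\end{equation}
Indeed, if $d\bar d-cs=1$, then $u^*=sv+\bar dv'$ satisfies $\det(u,u^*)=1$. Thus
$\bar a\equiv sv_2+\bar dv_2'\pmod q$, and~\eqref{eq:recip} follows from $q=dv_2+cv_2'$.

On the line $\det(v,u)=c$ we have
\[
u+h_i=(d+e_i)v+c_iv',\qquad c_i=c+\det(v,h_i),\qquad e_i=\det(h_i,v').
\]
We call a line in $\Lambda(v,\vp)$ \emph{good} if
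\begin{equation}\label{eq:good}
p_1\nmid n_1\prod_{i=2}^k\det(v,h_i-h_1)\qquad\text{and}\qquad p_i^2\nmid c_i\quad(1\le i\le k).
\end{equation}

\begin{lem}\label{lem:line}
Let $r=2(C+k+1)$ and $N=2Q/K$. The sum of $\Psi(u)$ over the points of $\cR$ on a good line is
$O(NK^{-1/2^{r}})$.
\end{lem}

\begin{proof}
The variable $d$ runs over an interval $I$ of length at most $N$. If $I$ is not empty, then
$0<|c_i|\le8KQ$. Put $c_i'=c_i/p_i$, which is coprime to $p_i$. By~\eqref{eq:recip} and the Chinese
remainder theorem,
\[
\Psi(u)=e(\phi(d))\prod_{i=1}^kg_i(d)f_i(d).
\]
Here $g_i$ is bounded by $1$ and has period $|c_i'|$, and
\[
f_i(d)=\mathbf 1_{p_i\nmid d+e_i}\,e\Bigl(\frac{n_i\overline{c_i'(d+e_i)}}{p_i}\Bigr),\qquad
\phi(d)=-\sum_{i=1}^k\frac{n_iv_2}{c_i(dv_2+cv_2'+h_{i,2})}.
\]

We apply Lemma~\ref{lem:vdC} $r$ times, with $H=\lfloor K\rfloor$ and with the steps
\[
s_j=|c_j'|\le8Q/K^3\quad(j\le k),\qquad s_j=p_2\cdots p_k\ll Q^{1/5}\quad(k<j\le r).
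\]
All of them satisfy $Hs_j\le N$. Differencing preserves periodicity. So the $j$th application
removes the factors coming from $g_j$ for $j\le k$, and the next one removes those coming from
$f_2\cdots f_k$. If $\Sigma$ denotes the sum in the lemma, we arrive at
\begin{equation}\label{eq:diff}
\Bigl(\frac{|\Sigma|}N\Bigr)^{2^r}\ll\frac1K
+\frac1N\Bigl|\sum_{d\in I'}\bigl(\Delta_{t_1}\cdots\Delta_{t_r}f_1\bigr)(d)\,e(\psi(d))\Bigr|.
\end{equation}
Here $t_j=l_js_j$ with $1\le l_j<K$, the interval $I'$ consists of those $d\in I$ with
$d+t_1+\dots+t_r\in I$, and $\psi$ is the iterated difference of $\phi$ with steps $t_1,\dots,t_r$.

By~\eqref{eq:qlarge} we have $\phi^{(r+1)}\ll Q^C(K^2/Q)^{r+2}\ll Q^{C-9r/10}$ on $I$. Also
$t_1\cdots t_r\ll Q^{k+r/4}$. Our choice of $r$ gives $\psi'\ll Q^{-1}$ on $I'$, so $e(\psi(d))$ can
be removed by partial summation.

Let $p=p_1$. By~\eqref{eq:good} we have $p\nmid c_1'$, and
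$c_i\equiv\det(v,h_i-h_1)\not\equiv0\pmod p$ for $i\ge2$. As $p>K$, none of the $t_j$ is divisible
by $p$. Apart from $O(1)$ classes $d\bmod p$, we have
\[
\bigl(\Delta_{t_1}\cdots\Delta_{t_r}f_1\bigr)(d)
=e\Bigl(\frac{n_1\overline{c_1'}}p\sum_{x\bmod p}\epsilon_x\,\overline{(d+e_1+x)}\Bigr),
\]
where terms with $\epsilon_x=0$ are omitted and
\[
\sum_{x\bmod p}\epsilon_xX^x=\prod_{j=1}^r(X^{t_j}-1)
\quad\text{in }\F_p[X]/(X^p-1)=\F_p[X]/(X-1)^p .
\]
The product vanishes at $X=1$ to order exactly $r<p$. Hence the $\epsilon_x$ are not all zero, and
the phase is a non-constant rational function with $O(1)$ simple poles. By Weil's
bound~\cite{Weil} the sum over a complete period is $O(\sqrt p)$. The last sum in~\eqref{eq:diff} is
therefore $O(Np^{-1/2}+p)=O(N/K)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:corr}}

For given $v$ and $\vp$, the set $\cR\cap\Lambda(v,\vp)$ lies on $O(KQ/[\vp])$ lines, with $O(Q/K)$
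points on each. Only $O(KQ/(P[\vp]))$ of these lines violate the second condition
in~\eqref{eq:good}. For given $v$ the first condition fails for $O(1)$ primes $p_1$, since it involves
a non-zero integer of size $Q^{O(1)}$. Thus the lines that are not good contribute
$O(Q^2/(\omega P))$ to~\eqref{eq:split}. Applying Lemma~\ref{lem:line} to the others, we get
\[
\cS\ll Q^2K^{-1/2^r}+Q^2K^{-1}(\log Q)^k,
\]
which proves the theorem. \qed

\section{Bounding the trilinear forms}\label{sec:tri}

\subsection{Opening the Kloosterman sums}

We assume the hypotheses of Theorem~\ref{thm:tri} with a small $\eta$ in place of $\eta_0$. Writing
$S(\bar bn,\ell+m;q)=\sum^*_{0<x\le q}e((n\overline{bx}+(\ell+m)x)/q)$ and $a=bx$, we find
\begin{equation}\label{eq:open}
\cK=\sum_{u\in\cT}\Phi(u)f_1(u)f_2(u).
\end{equation}
Here
\[
\cT=\{(a,q):\ Q<q\le2Q,\ 0<a\le bq\},\qquad\Phi(a,q)=\mathbf 1_{b\mid a}\,\gamma_qF_n(a,q),
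\]
with $\gamma_q=0$ for $q\notin(Q,2Q]$, and
\[
f_1(u)=\sum_{0\le\ell\le M}\alpha_\ell e(\phi_\ell(u)),\qquad
\phi_\ell(a,q)=\frac{\ell a}{bq}+\frac{A\sqrt\ell}q .
\]
The function $f_2$ is defined in the same way from $\beta_m$ and $B$.

On a small square, the frequencies of each $f_i$ lie near a curve. We use Theorem~\ref{thm:corr} to
show that, on most squares, $\Phi$ does not correlate with any product of two such functions. To add up
the squares we need a fourth moment bound. Its proof is a simple instance of the first spacing problem
of Bombieri and Iwaniec~\cite{BI}.

\begin{lem}\label{lem:L4}
For $i=1,2$ we have $\sum_{u\in\cT}|f_i(u)|^4\preccurlyeq Q^2$.
\end{lem}

\begin{proof}
It suffices to treat $f_1$. The term $\ell=0$ is harmless. We split the other terms into
$O(Q^{3\eta/2}\log Q)$ blocks, each contained in an interval $[L,2L)$, on which $\sqrt\ell$ varies by
at most $Q^{1/2-\eta}/10$. Then $\ell$ varies by at most $Q/5$ on each block, and it is enough to treat
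one block.

Expand the fourth power. The sum over $a$ equals $bq$ if $\ell_1+\ell_2=\ell_3+\ell_4$ and vanishes
otherwise. Put $j=\ell_1-\ell_3$, $j'=\ell_2-\ell_3$ and
$\theta=\sqrt{\ell_1}+\sqrt{\ell_2}-\sqrt{\ell_3}-\sqrt{\ell_4}$. Since
$\ell_1\ell_2-\ell_3\ell_4=jj'$, we have $|\theta|\gg|jj'|L^{-3/2}$. Moreover $|A\theta|/Q^2\le1/5$.
The Kusmin--Landau inequality and partial summation give
\[
\sum_{Q<q\le2Q}q\,e\Bigl(\frac{A\theta}q\Bigr)\ll Q^2\min\Bigl\{1,\frac Q{|A\theta|}\Bigr\}
\preccurlyeq Q^2\min\Bigl\{1,\frac L{|jj'|}\Bigr\}.
\]
The block therefore contributes
\[
\preccurlyeq L^{-2}\cdot L\cdot Q^2\sum_{|j|,|j'|\le L}\min\Bigl\{1,\frac L{|jj'|}\Bigr\}
\preccurlyeq Q^2. \qedhere
\]
\end{proof}

\subsection{Localisation}

Let $\delta_0=\min\{1/2,\delta(1,5),\dots,\delta(4,5)\}$ and
\[
J=\lceil Q^{\delta_0/7}\rceil .
\]
Fix a smooth function $w\ge0$, supported in $(0,1)^2$ and not identically zero. For large $Q$ we have
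$\sigma=\sum_{h\in\Z^2}w(h/J)^2\asymp J^2$. Let $\cT^\circ$ be the set of $u\in\Z^2$ with
$u+[0,J]^2\subseteq\cT$. Averaging~\eqref{eq:open} over shifts, we obtain
\begin{equation}\label{eq:local}
\cK=\frac1\sigma\sum_{u\in\cT^\circ}\sum_hw(h/J)^2\,(\Phi f_1f_2)(u+h)+\cK_\partial .
\end{equation}
The term $\cK_\partial$ involves only the $O(JQ)$ points of $\cT$ within distance $2J$ of its boundary,
with weights at most $1$. By H\"older's inequality and Lemma~\ref{lem:L4},
\begin{equation}\label{eq:boundary}
\cK_\partial\preccurlyeq(JQ)^{1/2}Q\ll Q^2J^{-1/4}.
\end{equation}

Let $\Gamma=(J^{-1}\Z/\Z)^2$. For $h\in[1,J]^2$ we have the finite Fourier expansion
\[
w(h/J)f_i(u+h)=\sum_{\xi\in\Gamma}\widehat f_{i,u}(\xi)e(\xi\cdot h),
\]
and
\[
\sum_{\xi\in\Gamma}|\widehat f_{i,u}(\xi)|^2\ll\cE_i(u),\qquad\text{where}\quad
\cE_i(u)=\frac1{J^2}\sum_{h\in[1,J]^2}|f_i(u+h)|^2 .
\]
Lemma~\ref{lem:L4} and the Cauchy--Schwarz inequality show that
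\begin{equation}\label{eq:energy}
\sum_{u\in\cT^\circ}\cE_i(u)^2\preccurlyeq Q^2 .
\end{equation}

We partition $(0,2bQ]\times(Q,2Q]$ into $O(J^2Q^{4\eta})$ rectangles $\cB$ with sides at most
$Q^{1-2\eta}/J$.

\begin{lem}\label{lem:support}
For each $\cB$ there are sets $\Omega_1,\Omega_2\subseteq\Gamma$ with $\#\Omega_i\preccurlyeq J$ such that
$\widehat f_{i,u}(\xi)$ is negligible whenever $u\in\cB\cap\cT^\circ$ and $\xi\notin\Omega_i$.
\end{lem}

\begin{proof}
Take $i=1$ and fix $u_0\in\cB$. The partial derivatives of $\phi_\ell$ of order $j$ are
$O_j(Q^{1-j+3\eta/2})$. Hence the derivatives of order $j\ge1$ of
\[
h\mapsto\phi_\ell(u+h)-\nabla\phi_\ell(u_0)\cdot h
\]
are $O_j(J^{-j})$ on $[0,J]^2$. By Poisson summation and integration by parts, the contribution of $\ell$
to $\widehat f_{1,u}(\xi)$ is negligible unless $\xi$ is within $Q^\eta/J$ of $\nabla\phi_\ell(u_0)$
modulo $\Z^2$. The curve $\ell\mapsto\nabla\phi_\ell(u_0)$, $0\le\ell\le M$, has length $O(Q^{3\eta/2})$.
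So only $O(JQ^{3\eta})$ points of $\Gamma$ are this close to it.
\end{proof}

For $u\in\cB$ let $T_u$ be the matrix with entries
\[
T_u(\xi,\zeta)=\frac1{J^2}\sum_{h\in[1,J]^2}\Phi(u+h)e((\xi+\zeta)\cdot h),
\qquad\xi\in\Omega_1,\ \zeta\in\Omega_2,
\]
and let $\|T_u\|$ be its operator norm. From~\eqref{eq:local} and Lemma~\ref{lem:support} we get
\begin{equation}\label{eq:KT}
\cK-\cK_\partial\ll1+\sum_{u\in\cT^\circ}\|T_u\|\,\cE_1(u)^{1/2}\cE_2(u)^{1/2}.
\end{equation}

\subsection{The local operator norms}

\begin{lem}\label{lem:norm}
We have $\sum_\cB\sum_{u\in\cB}\|T_u\|^4\preccurlyeq Q^2/J$.
\end{lem}

\begin{proof}
Fix $\cB$ and put $g_i(h)=\sum_{\xi\in\Omega_i}e(\xi\cdot h)$. Then $g_i(h)\preccurlyeq J$, and the sum of
$|g_i(h)|^2$ over $h\bmod J$ is $J^2\#\Omega_i\preccurlyeq J^3$. We have
\begin{align*}
\|T_u\|^4\le\operatorname{tr}\bigl((T_uT_u^*)^2\bigr)
=\frac1{J^8}\sum_{h_1,\dots,h_4\in[1,J]^2}&\Phi(u+h_1)\overline{\Phi(u+h_2)}\Phi(u+h_3)\overline{\Phi(u+h_4)}\\
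&\times g_1(h_1-h_4)g_2(h_1-h_2)g_1(h_3-h_2)g_2(h_3-h_4).
\end{align*}
The terms with $h_1=h_2$ and $h_3=h_4$ contribute
\[
\preccurlyeq J^{-8}\cdot J^2\sum_{h_1,h_3}|g_1(h_1-h_3)|^2\preccurlyeq J^{-1}
\]
in absolute value. The same holds for the terms with $h_1=h_4$ and $h_2=h_3$.

For any other quadruple we first sum over $u\in\cB$, noting that $g_1,g_2$ do not depend on $u$. The
multisets $\{h_1,h_3\}$ and $\{h_2,h_4\}$ differ. After equal shifts are merged, the product of the four
values of $\Phi$ therefore has the shape required in Theorem~\ref{thm:corr}, with numerators in
$\{0,\pm n,\pm2n\}$ that are not all zero. That theorem, with $2bQ$ in place of $Q$, bounds the sum over
$u$ by $O(Q^{2-\delta_0})$. These quadruples thus contribute $\preccurlyeq J^4Q^{2-\delta_0}$ for each
$\cB$. Altogether,
\[
\sum_\cB\sum_{u\in\cB}\|T_u\|^4\preccurlyeq Q^2J^{-1}+J^6Q^{2-\delta_0}\ll Q^2J^{-1}. \qedhere
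\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tri}}

We apply H\"older's inequality with four exponents equal to $4$ in~\eqref{eq:KT}.
By~\eqref{eq:boundary}, \eqref{eq:energy} and Lemma~\ref{lem:norm},
\[
\cK\preccurlyeq(Q^2)^{1/4}(Q^2/J)^{1/4}(Q^2)^{1/4}(Q^2)^{1/4}\ll Q^{2-\delta_0/28}.
\]
Since $\delta_0$ does not depend on $\eta$, the theorem follows with $\delta_1=\delta_0/56$ and a
sufficiently small $\eta_0=\eta$. \qed

\section{Bounding the discrepancy}\label{sec:disc}

\subsection{Smoothing}

Let $n$ be odd and large. For real $y$ we put
\[
E(y)=R(n,y)-N(n)\min\{1,\max\{0,y/n\}\},\qquad y^*=\max\{0,\min\{y,n-y\}\}.
\]
Fix a smooth even function $w\ge0$ supported in $[-1,1]$ with $\int w=1$, and let
\[
E_Z(y)=\int_\R E(y-Zs)w(s)\,ds .
\]
The following lemma is the method of~\cite{LPS1}. The choice $Z=n^{2/3}$ leads to~\eqref{eq:base}.

\begin{lem}\label{lem:spec}
For $1\le Z\le n$ and $y\in\R$ we have $E_Z(y)\ll n^{1/2+o(1)}(1+y^*/Z)^{1/2}$.
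\end{lem}

\begin{proof}
For $t\in[-1,1]$ and $m=n(1+t)/2$ write
\[
f(t)=\int_{-\infty}^{(y-m)/Z}w(s)\,ds=\sum_{k\ge0}a_kP_k(t).
\]
The term $k=0$ accounts for the main term, so~\eqref{eq:Deligne} gives
$|E_Z(y)|\le8\tau(n)\sqrt n\sum_{k\ge1}|a_k|$. We have $f^{(j)}\ll(n/Z)^j$ for $j=1,2$. Moreover, $f'$ is
supported on an interval of length $O(Z/n)$ on which $1-t^2\ll(y^*+Z)/n$. Legendre's differential equation
and Parseval's identity yield
\begin{align*}
\sum_{k\ge1}ka_k^2&\ll\int_{-1}^1(1-t^2)f'(t)^2\,dt\ll1+\frac{y^*}Z,\\
\sum_{k\ge1}k^3a_k^2&\ll\int_{-1}^1\bigl|((1-t^2)f'(t))'\bigr|^2dt\ll n^3 .
\end{align*}
Now apply the Cauchy--Schwarz inequality, with the first bound for $k\le n^2$ and the second for $k>n^2$.
\end{proof}

\subsection{Counting in thin bands}

\begin{prop}\label{prop:band}
There is an absolute constant $\delta_2>0$ such that the following holds for every sufficiently small
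$\eta>0$. If $Y=n^{2/3-\eta}$ and $y^*\ge n^{1-3\eta}$, then
\[
\sum_mr(m)r(n-m)w\Bigl(\frac{m-y}Y\Bigr)=N(n)\frac Yn+O\bigl(n^{2/3-\delta_2}\bigr).
\]
\end{prop}

\begin{proof}
Let $\kappa=\min\{\eta_0,\delta_1\}/20$. We take $\eta$ small in terms of $\kappa$ and set
\[
Q=Y^{1/2}n^{-\eta}=n^{1/3-3\eta/2},\qquad Q_1=n^{1/3-\kappa},\qquad
M=n^{1+4\eta}Q^{-2}=n^{1/3+7\eta}.
\]
Let $\widetilde w$ be a fixed smooth real function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put
\[
w_1(t)=w\Bigl(\frac{t-y}Y\Bigr),\qquad w_2(t)=\widetilde w\Bigl(\frac{t-n+y}Y\Bigr),\qquad
S_i(\alpha)=\sum_mr(m)w_i(m)e(m\alpha).
\]
On the support of $w_i$ we have $n^{1-3\eta}\ll t\le n$. By Lemma~\ref{lem:delta}, the sum in the
proposition is, up to a negligible error,
\begin{equation}\label{eq:circle}
\sum_{q\le Q}\ \sumstar_{a\bmod q}\int_{|z|<(qQ)^{-1+\eta}}p_q(z)\,(S_1S_2)\Bigl(\frac aq+z\Bigr)\,
e\Bigl(-n\Bigl(\frac aq+z\Bigr)\Bigr)dz .
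\end{equation}

\emph{Step 1: Poisson summation.}
We apply~\eqref{eq:Poisson} with $f(t)=w_i(t)e(zt)$ and insert~\eqref{eq:Bessel}. Note that
$|z|\le n^\eta/(qQ)$. If $|\xi|^2>M$, the phase $zt\pm|\xi|\sqrt t/q$ has derivative of size
\[
\asymp\frac{|\xi|}{q\sqrt t}\ge\frac{|\xi|}{\sqrt M}\cdot\frac{n^{2\eta}}{qQ}
\ge\frac{|\xi|}{\sqrt M}\cdot\frac{n^{4\eta}}Y .
\]
Integration by parts shows that these terms are negligible in total. So we may replace $S_i(a/q+z)$ by
$U_i+V_i$, where $U_i$ is the term $\xi=0$ and $V_i$ is the sum over $0<|\xi|^2\le M$. We have
\[
U_i=\pi q^{-2}G(a,0;q)\widehat w_i(z),\qquad\widehat w_i(z)=\int w_i(t)e(zt)\,dt .
\]

We claim that, for every $q\le Q$,
\begin{equation}\label{eq:L2}
\sumstar_{a\bmod q}\int_\R|U_i|^2dz\ll\frac Yq,\qquad
\sumstar_{a\bmod q}\int_\R|V_i|^2dz\preccurlyeq n^{1/3}.
\end{equation}
The first bound follows from Parseval's identity. For the second we also use the table of Gauss sums, and
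extend the sum over $a$ to all classes modulo $q_0$. This gives the bound
\[
\ll\frac1q\sum_{\substack{1\le m,m'\le M\\ m\equiv m'\bmod q_0}}r(m)r(m')
\Bigl|\int w_i(t)^2J_0\Bigl(\frac{2\pi\sqrt{mt}}q\Bigr)J_0\Bigl(\frac{2\pi\sqrt{m't}}q\Bigr)dt\Bigr|.
\]
By~\eqref{eq:Bessel} the integral is $\preccurlyeq Yqn^{-1/2}(mm')^{-1/4}$. It is negligible unless
$|\sqrt m-\sqrt{m'}|\le qn^{1/2+\eta}/Y$, which implies $|m-m'|\preccurlyeq q$. Thus each $m$ is paired
with $\preccurlyeq1$ values of $m'$. The total is
$\preccurlyeq Yn^{-1/2}\sum_{m\le M}m^{-1/2}\preccurlyeq n^{1/3}$, as claimed.

\emph{Step 2: the moduli $q\le Q_1$.}
By~\eqref{eq:L2}, the products $U_1V_2$, $V_1U_2$ and $V_1V_2$ contribute to~\eqref{eq:circle}
\begin{equation}\label{eq:smallq}
\preccurlyeq\sum_{q\le Q_1}\bigl(n^{1/2}q^{-1/2}+n^{1/3}\bigr)\ll n^{2/3-\kappa/2}.
\end{equation}
For $q\equiv2\pmod4$ we have $U_i=0$, and for $4\mid q$ the Ramanujan sum $S(n,0;q)$ vanishes.
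By~\eqref{eq:Gauss}, the product $U_1U_2$ therefore contributes
\[
\pi^2\sum_{\substack{q\le Q_1\\ q\text{ odd}}}\frac{S(n,0;q)}{q^2}
\int_{|z|<(qQ)^{-1+\eta}}p_q(z)\widehat w_1(z)\widehat w_2(z)e(-nz)\,dz .
\]
The integral is always $O(Y)$. Its part with $|z|>Q^{-2}=n^{2\eta}/Y$ is negligible. For $q\le Q^{1/2}$,
Lemma~\ref{lem:delta} then shows that it differs negligibly from $\int w_1(t)w_2(n-t)\,dt=Y$. We have
$|S(n,0;q)|\le\gcd(n,q)$ and
\[
\pi^2\sum_{q\text{ odd}}\frac{S(n,0;q)}{q^2}=8\sum_{d\mid n}\frac1d=\frac{N(n)}n .
\]
Hence $U_1U_2$ contributes
\begin{equation}\label{eq:mainterm}
N(n)\frac Yn+O\bigl(\tau(n)YQ^{-1/2}\bigr)=N(n)\frac Yn+O(n^{3/5}).
\end{equation}

\emph{Step 3: the moduli $Q_1<q\le Q$.}
We first replace $W(x)$ in~\eqref{eq:Bessel} by its limit. This changes $V_i$ by
\[
\preccurlyeq\frac Yq\sum_{m\le M}\Bigl(\frac q{\sqrt{mn}}\Bigr)^{3/2}\preccurlyeq n^{1/6}.
\]
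The arcs in~\eqref{eq:circle} have total length $\preccurlyeq1$. By~\eqref{eq:L2}, the integral of
$|U_i+V_i|^2$ over all of them is $\preccurlyeq n^{2/3}$. So the resulting change in~\eqref{eq:circle} is
$\preccurlyeq n^{1/2}$.

Each $U_i+V_i$ has now become a sum of three terms
\[
\frac\pi{q^2}\int w_i(t_i)e(zt_i)\sum_{|\xi|^2\le M}G(a,\xi;q)\,
\psi\Bigl(\frac{|\xi|\sqrt{t_i}}q\Bigr)dt_i,
\]
where
\[
\psi(x)=\mathbf 1_{x=0}\qquad\text{or}\qquad
\psi(x)=\mathbf 1_{x>0}\,\frac{e(\pm x\mp1/8)}{2\pi\sqrt x}.
\]
Choose one of these terms for each $i$. We restrict $q$ to one row of the table and to a range
$R<q\le2R$ with $Q_1\le R\le Q$. For fixed $z,t_1,t_2$ we sum over $a$ by~\eqref{eq:Gauss}. For
$1\le m\le M$ we have
\[
R^{1/2}(mt_i)^{-1/4}\le(R^2M/t_i)^{1/4}m^{-1/2}\preccurlyeq m^{-1/2}.
\]
The remaining sum over $q,\xi,\xi'$ is therefore a constant of size $\preccurlyeq R^{-2}$ times a form $\cK$
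with moduli $q_0$ and coefficients satisfying~\eqref{eq:coeff}. Here $\gamma_{q_0}$ absorbs $p_q(z)$, the
powers of $q/R$ and all restrictions on $q$, and
\[
A=\pm\frac{q_0}q\sqrt{gt_1},\qquad B=\pm\frac{q_0}q\sqrt{gt_2}.
\]
The ratio $q_0/q$ is constant in each row. We have $n^{1/3-\kappa}\le R\le n^{1/3}$ and
$n^{1/2-3\eta/2}\ll|A|,|B|\ll n^{1/2}$. Since $\kappa\le\eta_0/20$ and $\eta$ is small, the hypotheses of
Theorem~\ref{thm:tri} hold with $R$ or $R/2$ in place of $Q$. Integrating over $z,t_1,t_2$, we find that this
range contributes
\begin{equation}\label{eq:largeq}
\preccurlyeq\frac{Y^2}{RQ}\,R^{-\delta_1}\preccurlyeq n^{2/3+\kappa-\delta_1/4}\le n^{2/3-4\kappa}.
\end{equation}
There are $O(\log n)$ such ranges. Combining~\eqref{eq:smallq}, \eqref{eq:mainterm} and~\eqref{eq:largeq}, we
obtain the proposition with $\delta_2=\kappa/3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

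Fix $\eta\le\delta_2/4$ so small that Proposition~\ref{prop:band} holds, and let
\[
Y=n^{2/3-\eta},\qquad Z=n^{2/3+2\eta}.
\]
We show that
\begin{equation}\label{eq:EY}
E_Y(y)\ll n^{2/3-\eta+o(1)}\qquad\text{for all }y\in\R .
\end{equation}
If $y^*\le2n^{1-3\eta}$, this follows directly from Lemma~\ref{lem:spec}. Otherwise
Proposition~\ref{prop:band} applies at every point $y'$ with $|y'-y|\le Z$, and gives
\[
E_Y'(y')=\frac1Y\Bigl(\sum_mr(m)r(n-m)w\Bigl(\frac{m-y'}Y\Bigr)-N(n)\frac Yn\Bigr)\ll n^{\eta-\delta_2}.
\]
The two smoothings commute, so
\begin{align*}
E_Y(y)&=\int E_Y(y-Zs)w(s)\,ds+O\bigl(Zn^{\eta-\delta_2}\bigr)\\
&=\int E_Z(y-Ys)w(s)\,ds+O\bigl(n^{2/3-\eta}\bigr).
\end{align*}
By Lemma~\ref{lem:spec} we have $E_Z\ll n^{2/3-\eta+o(1)}$ everywhere, and~\eqref{eq:EY} follows.

Finally, $R(n,y)$ is non-decreasing in $y$ and $N(n)/n\ll\log n$. Hence
\[
E_Y(y-Y)-O(Y\log n)\le E(y)\le E_Y(y+Y)+O(Y\log n).
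\]
This proves Theorem~\ref{thm:main} with $\delta=\eta/2$. \qed

\end{document}
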